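\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=3cm,right=3cm,bottom=3.4cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator*{\avg}{avg}

\begin{document}
\title[Weak approximation for the Yang--Mills energy]{Weak approximation and partial regularity for Yang--Mills connections in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

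\begin{abstract}
Let $G$ be a compact Lie group and $\Omega\subset\R^n$ a bounded convex domain. We prove that every $G$-connection $A\in L^2(\Omega)$ of finite Yang--Mills energy
$$\int_\Omega|dA+A\wedge A|^2$$
is the $L^2$ limit of smooth connections whose energies are at most a fixed multiple of that of $A$. This solves the weak approximation problem for connections in every dimension.

The proof uses singular unit sections in codimension four, similar to those used by Parise, Pigati and Stern for the abelian Higgs model. Since pure Yang--Mills theory has no Higgs field, we construct one. Its covariant derivative is bounded pointwise by the square root of the maximal function of the curvature.

The same construction gives global gauges with no smallness assumption, and Coulomb gauges for all $L^2$ connections whose curvature has small Morrey norm. It follows that, for every $n\ge5$, stationary weak Yang--Mills connections are smooth outside a closed set of vanishing $(n-4)$-dimensional measure.
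\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and motivation}
The variational theory of the Yang--Mills energy in dimension four rests on Uhlenbeck's theorem \cite{Uhl}, which turns a small $L^2$ bound on the curvature into a $W^{1,2}$ bound on the connection, in a suitable gauge. In dimension $n\ge5$ the energy is supercritical. Smooth connections of bounded energy can then develop topological singularities, and the space of Sobolev connections has to be enlarged.

For solutions of the Yang--Mills equations, this degeneration was analyzed by Tian \cite{Tian}. Meyer--Rivi\`ere \cite{MR} and Tao--Tian \cite{TT} extended Uhlenbeck's theorem to Morrey spaces. They obtained regularity theorems for stationary connections which are assumed to be, respectively, approximable by smooth connections with Morrey bounds, or smooth off a small closed set. Petrache and Rivi\`ere \cite{PR17,PR18} then introduced a weakly closed space of \emph{weak connections}. These are $L^2$ connections with $L^2$ curvature whose restrictions to generic four-dimensional slices are Sobolev connections. They showed that weak connections are strong limits of connections with singularities of codimension five. In dimension five, partial regularity was proved for minimizers in \cite{PR17}, and for stationary weak connections by Caniato and Rivi\`ere \cite{CR}.

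Two basic questions about this theory have, to our knowledge, remained open for $n\ge6$.
\begin{itemize}
\item Is every weak connection a limit of \emph{smooth} connections with bounded energy?
\item Does partial regularity hold for every stationary weak connection?
\end{itemize}

The first is the gauge-theoretic form of the weak approximation problem for Sobolev maps. There the answer is positive in some cases \cite{BBC,Haj} and negative in others \cite{Bet20}. To remove a singularity one fills it with an integer rectifiable current and inserts bubbles along the filling, so the mass of the filling must be controlled by the energy. For maps to $S^2$, the coarea formula provides such a filling \cite{ABL}.

For connections, the Chern--Weil form $\tr(F\wedge F)$ provides a filling with \emph{real} coefficients. In dimension five the filling is one-dimensional and this is enough; compare \cite{Iso}. In higher dimension, real and integer fillings can have different least masses (see \cite{White,Young}), and there is no map to which the coarea formula could be applied.

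Our approach has parallels with the work of Parise, Pigati and Stern \cite{PPS} on the self-dual $U(1)$-Yang--Mills--Higgs energies; see \cite{PPS3} for codimension three. Their starting point is that a gauge-invariant Jacobian of the Higgs field is dominated pointwise by the energy density. They realize cycles as singular sets of unit sections, and produce integer fillings by averaging over zero sets. They then build smooth configurations by cutting off the flat connection determined by a singular unit section. We show that a similar averaging and cutoff apply to the pure Yang--Mills energy, once a Higgs field with the right pointwise bound has been found.

\subsection{Approximation results for the Yang--Mills energy}
Let $G\subseteq U(m)$ be a compact Lie group with Lie algebra $\g$. Let $\Omega\subset\R^n$, $n\ge3$, be bounded, open and convex. For $p>1$ we set
$$\A^p(\Omega):=\{A\in L^2(\Omega;\Lambda^1\otimes\g)\ :\ F_A:=dA+A\wedge A\in L^p(\Omega)\},$$
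where $dA$ is taken in the sense of distributions. No condition is imposed on slices, so $\A^2(\Omega)$ contains the weak connections of \cite{PR17,PR18}.

\begin{theorem}[Approximation]\label{thm.main}
The following hold.
\begin{enumerate}
\item[(i)] For every $A\in\A^2(\Omega)$ there are connections $A_j$, smooth on $\bar\Omega$, such that $A_j\to A$ in $L^2$, $F_{A_j}\rightharpoonup F_A$ weakly in $L^2$, and
$$\int_\Omega|F_{A_j}|^2\le C(\Omega,G)\int_\Omega|F_A|^2.$$
\item[(ii)] If $1<p<2$, for every $A\in\A^p(\Omega)$ there are connections $A_j$, smooth on $\bar\Omega$, such that $A_j\to A$ in $L^2$ and $F_{A_j}\to F_A$ strongly in $L^p$.
\end{enumerate}
\end{theorem}

\begin{remark}
For $n\ge5$, the convergence of curvatures in (i) cannot be strong in general. Pull back a charge-one $SU(2)$ connection on $S^4$ by the radial projection of the ball $B^5$, and trivialize it off a ray. This gives $A\in\A^2(B^5)$ with $d\tr(F_A\wedge F_A)=\pm8\pi^2\delta_0$, whereas an $L^1$ limit of closed forms is closed. Products give examples in higher dimension. We do not determine the best constant in (i).
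\end{remark}

The heart of the paper is the following estimate. Here $M$ is the Hardy--Littlewood maximal operator, and $DS:=dS-SA$ is the covariant derivative of a matrix field $S$ with $m$ columns.

\begin{theorem}[A Higgs field controlled by the curvature]\label{thm.frame}
Let $p>1$, $A\in\A^p(\Omega)$ and $\tau>0$. There exists $S\in W^{1,2}(\Omega;\Hom(\C^m,\ell^2))$ such that, almost everywhere,
$$S^*S=I\quad\text{and}\quad|DS|^2\le C(\Omega,G)\,(MF_A+\tau^2).$$
\end{theorem}

Thus $|DS|^4$, which dominates the four-dimensional gauge-invariant Jacobians of $S$, is bounded pointwise by $C(MF_A+\tau^2)^2$. This plays the role of the Jacobian bound in \cite{PPS}. For $G=SU(2)$, the rest of the argument can be pictured as follows. A random combination of the rows of $S$ is a section vanishing in codimension four, and its zero set is the missing integer filling. Off this set the section determines a flat connection. Replacing $A$ by this flat connection in a thin tube around the zero set costs, on average, at most $C\int|DS|^4$.

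Several ingredients have earlier sources. Isometric embeddings of a bundle into a trivial one go back to Narasimhan--Ramanan \cite{NR}. Tao and Tian \cite{TT} built gauges on an increasing family of sets by averaging parallel transport, for connections with small Morrey curvature which are smooth off a small set. Extension from sublevel sets of a maximal function is the Lipschitz truncation of Acerbi--Fusco \cite{AF}. Averaging over singular retractions is due to Hardt--Lin \cite{HL}, and was applied to weak density by Haj\l asz \cite{Haj}. The new point is that enlarging the target at each scale removes every smallness assumption and yields a pointwise bound.

\subsection{Applications to compactness and to stationary connections}
For $g\in W^{1,2}(\Omega,G)$ we write $A^g:=gAg^{-1}-dg\,g^{-1}$.

\begin{corollary}[Global gauges]\label{cor.gauge}
Assume that $\g$ is semisimple.
\begin{enumerate}
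\item[(i)] If $1<p<2$ and $A\in\A^p(\Omega)$, there is $g\in W^{1,2}(\Omega,G)$ with
$$\|A^g\|_{L^{2p}}^2\le C(\Omega,G,p)\|F_A\|_{L^p}.$$
\item[(ii)] Let $A_j\in\A^2(\Omega)$ have bounded energy. After gauge transformations and along a subsequence, $A_j\rightharpoonup A$ in $L^3$ and $F_{A_j}\rightharpoonup F_A$ in $L^2$, for some $A\in\A^2(\Omega)$.
\end{enumerate}
\end{corollary}

The flat case of (i) is due to Auckly--Kapitanski \cite{AK}, and global gauges in dimension four were constructed in \cite{PR14}. Part (ii) is a version of the closure theorems of \cite{PR17,PR18} which needs no slicing condition. Together with Theorem \ref{thm.main}, it identifies $\A^2(\Omega)$ as exactly the set of limits of smooth connections with bounded energy.

A connection $A\in L^2_{loc}$ with $F=F_A\in L^2_{loc}$ is a \emph{stationary weak Yang--Mills connection} if
\begin{equation}\label{ym}
\int\langle F,d\varphi+[A\wedge\varphi]\rangle=0,\qquad
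\int\Big(|F|^2\operatorname{div}X-2\sum_{i,j,k}\langle F_{ij},F_{kj}\rangle\partial_iX_k\Big)=0
\end{equation}
for all smooth, compactly supported $\g$-valued one-forms $\varphi$ and vector fields $X$. Here $|F|^2=\sum_{i<j}|F_{ij}|^2$.

\begin{theorem}[Partial regularity]\label{thm.reg}
Let $n\ge5$, let $G$ be any compact Lie group, and let $A$ be a stationary weak Yang--Mills connection on an open subset of $\R^n$. There is a relatively closed set $\Sigma$ with $\mathcal H^{n-4}(\Sigma)=0$ such that, near every point outside $\Sigma$, the connection $A^g$ is smooth for some $g\in W^{1,2}$.
\end{theorem}

This removes the approximability and admissibility hypotheses of \cite{MR,TT}, and extends the result of \cite{CR} to all dimensions.

\section{Notation and preliminaries}

Matrices carry the Hilbert--Schmidt norm, and $\avg$ denotes a mean value. Constants $C,c>0$ depend only on $\Omega$, $G$ and $p$. By convexity,
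\begin{equation}\label{dens}
|\Omega\cap B_r(x)|\ge cr^n\qquad\text{for }x\in\Omega,\ r\le\diam\Omega.
\end{equation}
We set $Mf(x):=\sup_{r>0}r^{-n}\int_{\Omega\cap B_r(x)}|f|$, and recall that $M$ is of weak type $(1,1)$ and bounded on $L^p$ for $p>1$.

Let $a$ be a one-form with $a\in L^s$ and $da\in L^q$, where $1\le s,q<\infty$. Pulling back by a contraction toward an interior point and convolving, we get forms $a_k$, smooth on $\bar\Omega$, with $a_k\to a$ in $L^s$ and $da_k\to da$ in $L^q$. If $A\in\A^p(\Omega)$, then $dA=F_A-A\wedge A\in L^1$. Hence there are smooth $A_k$ with
\begin{equation}\label{moll}
A_k\to A\ \text{ in }L^2,\qquad F_{A_k}\to F_A\ \text{ in }L^1.
\end{equation}
For $g\in W^{1,2}(\Omega,G)$ and a real function $\chi\in W^{1,2}\cap L^\infty$, we have
\begin{equation}\label{rules}
A^g=-(Dg)g^{-1},\quad F_{A^g}=gF_Ag^{-1},\quad F_{\chi A}=\chi F_A+d\chi\wedge A+(\chi^2-\chi)A\wedge A.
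\end{equation}
For smooth $A$ these follow from the product rule, and \eqref{moll} gives the general case.

We will use a covariant chain rule. Let $T\in W^{1,2}(\Omega;\C^{N\times m})$, and let $\Psi$ be a Lipschitz matrix-valued map with $\Psi(Tu)=\Psi(T)u$ for $u\in G$. Then
\begin{equation}\label{chain}
|D(\Psi(T))|\le C\operatorname{Lip}\Psi(T)\,|DT|,
\end{equation}
where $\operatorname{Lip}\Psi(T)$ is the local Lipschitz constant at $T$. If instead $\Psi$ is $G$-invariant, the same bound holds for $d(\Psi(T))$. Indeed, on almost every line parallel to a coordinate vector $e$, let $u$ be an absolutely continuous $G$-valued solution of $u'=-A_eu$. Then $(Tu)'=(D_eT)u$, and it suffices to compose $\Psi$ with the curve $Tu$.

Finally, we need two classical facts. Every compact Lie group has $\pi_2(G)=0$. Smooth maps are strongly dense in $W^{1,2}(B^n,G)$, for this reason, by Bethuel's theorem \cite{Bet91}. Dilating first, we see that $C^\infty(\bar\Omega,G)$ is dense in $W^{1,2}(\Omega,G)$.

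\section{A Higgs field controlled by the curvature}

Throughout this section we fix $A\in\A^p(\Omega)$ and write $F=F_A$.

\subsection{Averaged parallel transport}
For a smooth connection, let $P(x,y)\in G$ be the parallel transport of $d+A$ from $y$ to $x$ along the segment. We recall the standard bounds
\begin{equation}\label{stokes}
|P(x,v)P(v,w)-P(x,w)|\le C\int_{\triangle(x,v,w)}|F|,\qquad
|P(x,w)-\tilde P(x,w)|\le C\int_{[x,w]}|A-\tilde A|,
\end{equation}
where $\triangle$ is the solid triangle and $\tilde P$ is the transport of a second connection $\tilde A$.

For our rough connection, take $A_k$ as in \eqref{moll}, with transports $P_k$. By the weak type inequality we may pass to a subsequence and find a Borel set $Z\subseteq\Omega$ of full measure on which
$$MF<\infty,\qquad M(A_k-A)\to0,\qquad M(F_{A_k}-F)\to0.$$
For $x\in Z$, the second bound in \eqref{stokes} gives
$$\int_\Omega|P_k(x,w)-P_l(x,w)|\,dw\le C\int_0^1s^{-n}\int_{\Omega\cap B_{s\diam\Omega}(x)}|A_k-A_l|\,ds\le CM(A_k-A_l)(x).$$
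Hence $P_k(x,\cdot)$ converges in $L^1$ to a $G$-valued map $P(x,\cdot)$. We put $P(w,x):=P(x,w)^{-1}$ and, for distinct $x,y\in Z$,
$$U(x,y):=\avg_{v\in\Omega\cap B_{|x-y|}(x)}P(x,v)P(v,y).$$
This matrix has operator norm at most one. It is the pointwise limit of the analogous averages for $A_k$, so it is a Borel function of $(x,y)$.

\begin{lemma}\label{lem.key}
Let $q\in\Omega$, $R>0$, and let $x,y\in Z\cap B_{3R}(q)$ be distinct. Then
\begin{equation}\label{key}
\avg_{w\in\Omega\cap B_R(q)}|U(x,y)-P(x,w)P(w,y)|\le C|x-y|\,R\,(MF(x)+MF(y)).
\end{equation}
In particular,
\begin{equation}\label{nearG}
\dist(U(x,y),G)\le C|x-y|^2(MF(x)+MF(y)).
\end{equation}
\end{lemma}

\begin{proof}
By the choice of $Z$, it suffices to treat smooth connections. We may assume $R\le\diam\Omega$. Set $r:=|x-y|$, and let $v,w$ be independent uniform random points of $\Omega\cap B_r(x)$ and $\Omega\cap B_R(q)$. By \eqref{stokes},
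$$|P(x,v)P(v,y)-P(x,w)P(w,y)|\le C\int_{\triangle(x,v,w)}|F|+C\int_{\triangle(y,v,w)}|F|.$$
Both triangles have area at most $CrR$. Fix $s,s'>0$ with $s+s'\le1$, and consider the point
$$z:=x+s(v-x)+s'(w-x)\in\Omega.$$
With $\rho:=\max\{sr,s'R\}$, we have $|z-x|\le6\rho$. Conditioning on $w$ if $\rho=sr$, and on $v$ otherwise, we see from \eqref{dens} that the law of $z$ has density at most $C\rho^{-n}$. Hence $\E|F(z)|\le CMF(x)$.

Integrating in $s,s'$, the expectation of the first triangle integral is at most $CrR\,MF(x)$. The second is treated in the same way, with $y$ in place of $x$. This proves \eqref{key}, and the choice $q=x$, $R=r$ gives \eqref{nearG}.
\end{proof}

\begin{lemma}\label{lem.sob}
Let $S:Z\to\C^{N\times m}$ be bounded and measurable. Assume that, for some $h\in L^2(\Omega)$,
$$|S(x)U(x,y)-S(y)|\le|x-y|(h(x)+h(y))\qquad\text{for all distinct }x,y\in Z.$$
Then $S\in W^{1,2}(\Omega)$ and $|DS|\le2\sqrt n\,h$ almost everywhere.
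\end{lemma}

\begin{proof}
Let $e$ be a unit vector and $\Omega_s:=\{x\in\Omega:\dist(x,\partial\Omega)>s\}$. We claim that
\begin{equation}\label{consist}
\int_{\Omega_s}\Big|U(x,x+se)-I-\int_0^sA_e(x+\sigma e)\,d\sigma\Big|\,dx\le Cs^2\big(\|F\|_{L^1}+\|A\|_{L^2}^2\big).
\end{equation}
By \eqref{moll} we may assume that $A$ is smooth. Then \eqref{stokes} gives
$$|U(x,x+se)-P(x,x+se)|\le C\avg_{v\in B_1(0)}\int_{\triangle(x,x+sv,x+se)}|F|,$$
whose integral over $\Omega_s$ is at most $Cs^2\|F\|_{L^1}$. Also, $\partial_sP(x,x+se)=P(x,x+se)A_e(x+se)$, so that
$$\Big|P(x,x+se)-I-\int_0^sA_e(x+\sigma e)\,d\sigma\Big|\le Cs\int_0^s|A(x+\sigma e)|^2\,d\sigma.$$
The claim follows. Combining it with the hypothesis, we get
$$\Big|\frac{S(x+se)-S(x)}s-S(x)A_e(x)\Big|\le h(x)+h(x+se)+o(1),$$
where the error tends to zero in $L^1_{loc}$ as $s\to0$. Therefore the distribution $\partial_eS-SA_e$ is a function bounded by $2h$.
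\end{proof}

\subsection{Extension of almost parallel frames}
Set
$$V_N:=\{T\in\C^{N\times m}:T^*T=I\},\qquad Z_t:=\{x\in Z:MF(x)\le t^2\}.$$
We call a matrix field $S$ on a set $E\subseteq Z$ \emph{$L$-parallel} if
$$|S(x)U(x,y)-S(y)|\le L|x-y|\qquad\text{for all distinct }x,y\in E.$$
It is essential that the constants in the next lemma do not depend on $N$.

\begin{lemma}\label{lem.ext}
There are $K\ge2$ and $\kappa\in(0,1)$, depending only on $\Omega$ and $G$, with the following property. Let $t>0$, let $E\subseteq Z_t$ (possibly empty), and let $S:E\to V_N$ be $t$-parallel.
\begin{enumerate}
\item[(i)] For some $N'\ge N$, there is a measurable $Kt$-parallel map $S':Z_t\to V_{N'}$ which equals $S$, completed by zero rows, on $E$.
\item[(ii)] If $S$ takes values in $G$, and $\dist(x,E)<\kappa/t$ for all $x\in Z_t$, then $S$ has a measurable $Kt$-parallel extension $S':Z_t\to G$.
\end{enumerate}
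\end{lemma}

\begin{proof}
Let $R:=c_0/t$, where $c_0>0$ is a small constant, and let $\{q_j\}$ be a maximal $R$-separated subset of $Z_t$. This set is finite. Choose $Ct$-Lipschitz functions $\psi_j:\R^n\to[0,1]$, vanishing outside $B_{2R}(q_j)$, with $\sum_j\psi_j=1$ on $Z_t$. The balls $B_{3R}(q_j)$ have bounded overlap.

\emph{Local gauges.} For $x\in Z_t\cap B_{3R}(q_j)$, define
$$\Phi_j(x):=\avg_{w\in\Omega\cap B_R(q_j)}P(q_j,w)P(w,x).$$
This is a measurable function of $x$. Applying \eqref{key} to the pair $(q_j,x)$, we see that $\Phi_j(x)$ lies within $Cc_0^2$ of $G$. We fix $c_0$ so that $\Phi_j(x)^{-1}$ has operator norm at most $2$. Moreover,
$$\Phi_j(x)U(x,y)-\Phi_j(y)=\avg_wP(q_j,w)P(w,x)\big[U(x,y)-P(x,w)P(w,y)\big].$$
Hence, by \eqref{key}, $\Phi_j$ is $Ct$-parallel on $Z_t\cap B_{3R}(q_j)$.

Consequently, if $f$ is a bounded $Ct$-Lipschitz matrix field vanishing outside $B_{2R}(q_j)$, then $f\Phi_j$ is $Ct$-parallel on all of $Z_t$. For $|x-y|\le R$ this follows from
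$$f(x)\Phi_j(x)U(x,y)-f(y)\Phi_j(y)=f(x)\big[\Phi_j(x)U(x,y)-\Phi_j(y)\big]+[f(x)-f(y)]\Phi_j(y),$$
and for $|x-y|>R$ it follows from boundedness.

\emph{Linear extension.} On $E\cap B_{3R}(q_j)$, put $T_j:=S\Phi_j^{-1}$. Then
$$T_j(x)-T_j(y)=\big[S(x)\Phi_j(x)^{-1}\Phi_j(y)-S(y)\big]\Phi_j(y)^{-1},$$
and $\Phi_j(x)^{-1}\Phi_j(y)$ differs from $U(x,y)$ by at most $Ct|x-y|$. Thus $T_j$ is $Ct$-Lipschitz, and $|T_j|\le2\sqrt m$. By Kirszbraun's theorem, followed by projection onto a ball, $T_j$ extends to $\R^n$ with the same bounds. If $E\cap B_{3R}(q_j)$ is empty, we take $T_j=0$. The field
$$\tilde S:=\sum_j\psi_jT_j\Phi_j$$
is bounded and $Ct$-parallel on $Z_t$, and equals $S$ on $E$.

Suppose that $x\in Z_t$, $y\in E$ and $0<t|x-y|<\kappa$. By \eqref{nearG} there is $u\in G$ with $|U(x,y)-u|\le C\kappa^2$, and hence
\begin{equation}\label{close}
|\tilde S(x)-S(y)u^{-1}|\le C\kappa.
\end{equation}
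We fix $\kappa$ so small that the right-hand side is less than $\frac12$, and less than half the radius of a tubular neighborhood of $G$ in $\C^{m\times m}$.

\emph{New rows.} In case (i), let $\eta:=\min\{1,t\dist(\cdot,E)\}$, with $\eta\equiv1$ if $E$ is empty. Let $\hat S$ be the matrix obtained by placing all the blocks $\eta\psi_j\Phi_j$ below $\tilde S$. By bounded overlap, $\hat S$ is bounded and $Ct$-parallel. It agrees with $S$, completed by zero rows, on $E$.

We claim that $\hat S^*\hat S\ge cI$ on $Z_t$. Where $\eta<\kappa$, this follows from \eqref{close}. Where $\eta\ge\kappa$, it holds because some $\psi_j$ is at least $c$, and $\Phi_j^{-1}$ is bounded. We set
$$\Pi(T):=T(T^*T)^{-1/2}.$$
On the set $\{cI\le T^*T\le CI\}$, this map is Lipschitz with a constant independent of the number of rows.

In case (ii), we take instead $\hat S:=\tilde S$, and let $\Pi$ be the nearest point projection onto $G$. By \eqref{close}, $\hat S$ takes values in a $G$-invariant neighborhood of $G$ on which $\Pi$ is Lipschitz.

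\emph{Normalization.} In both cases $\Pi(Tu)=\Pi(T)u$ for $u\in G$, and $S':=\Pi(\hat S)$ extends $S$. Let $x,y\in Z_t$ with $0<t|x-y|\le1$. By \eqref{nearG} there is $u\in G$ with $|U(x,y)-u|\le Ct|x-y|$. Then $|\hat S(x)u-\hat S(y)|\le Ct|x-y|$. Applying $\Pi$ and replacing $u$ by $U(x,y)$, we obtain
$$|S'(x)U(x,y)-S'(y)|\le Ct|x-y|.$$
For $t|x-y|>1$ the same bound is trivial.
\end{proof}

\subsection{Proof of Theorem \ref{thm.frame}}\label{sec.ind}
Let $t_k:=K^k\tau$. Lemma \ref{lem.ext}(i), with $E=\emptyset$, gives a $t_1$-parallel frame $S_0$ on $Z_{t_0}$. Given a $t_{k+1}$-parallel frame $S_k$ on $Z_{t_k}$, apply the lemma with $t=t_{k+1}$ and $E=Z_{t_k}$. We obtain a $t_{k+2}$-parallel extension $S_{k+1}$ on $Z_{t_{k+1}}$. Since $Z=\bigcup_kZ_{t_k}$, these maps define a measurable $S:Z\to\Hom(\C^m,\ell^2)$ with $S^*S=I$.

Let $h:=(MF+\tau^2)^{1/2}$, which lies in $L^2$ because $p>1$. Given distinct $x,y\in Z$, let $k$ be the first index with $x,y\in Z_{t_k}$. Then $t_k\le K\max\{h(x),h(y)\}$, so that
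$$|S(x)U(x,y)-S(y)|\le K^2|x-y|(h(x)+h(y)).$$
We apply Lemma \ref{lem.sob} to the first $N$ rows of $S$ and let $N\to\infty$. This gives $|DS|\le Ch$. Finally, $dS=DS+SA\in L^2$. \qed

\section{Singular unit sections and the recovery sequence}

In the first subsection, $G$ is connected and simply connected, so that $\pi_0(G)$, $\pi_1(G)$ and $\pi_2(G)$ all vanish.

\subsection{Random singular gauges}
Set $N:=m+4$, and let $\gamma$ be the standard Gaussian measure on $\C^{N\times m}$. The next lemma replaces the map $u\mapsto u/|u|$, which serves the same purpose for $SU(2)=S^3\subset\C^2$.

\begin{lemma}\label{lem.retr}
There are a Lipschitz function $\varrho:\C^{N\times m}\to[0,1]$ and a locally Lipschitz map $\mathcal R:\{\varrho>0\}\to G$ such that
$$\varrho(Tu)=\varrho(T),\qquad\mathcal R(Tu)=\mathcal R(T)u\quad\text{for }u\in G,\qquad\operatorname{Lip}\mathcal R\le C/\varrho,$$
and
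\begin{equation}\label{tube}
\int_{\{\varrho\le\delta\}}(1+|T|)^4\,d\gamma\le C\delta^4\qquad\text{for all }\delta>0.
\end{equation}
\end{lemma}

\begin{proof}
The group $G$ acts freely on $V_N$ from the right. Fix a smooth triangulation of the closed manifold $X:=V_N/G$. Since $G$ is $2$-connected, the bundle $V_N\to X$ has a Lipschitz section over the $3$-skeleton $X^3$.

Let $Y$ be the dual skeleton, namely the union of the simplices of the barycentric subdivision with no vertex in $X^3$. It has codimension four. Each simplex of the subdivision is the join of a face in $X^3$ and a face in $Y$. Sliding along the join segments deforms $X\setminus Y$ onto $X^3$, with bounded speed and with local Lipschitz constant at most $C/\dist(\cdot,Y)$.

Transport the section back along these segments, using a fixed smooth connection on $V_N\to X$. This gives a section $\sigma$ over $X\setminus Y$ with $\operatorname{Lip}\sigma\le C/\dist(\cdot,Y)$. For $Q\in V_N$, define
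$$\varrho_0(Q):=\min\{1,\dist([Q],Y)\},$$
and define $\mathcal R_0(Q)\in G$ by $Q=\sigma([Q])\mathcal R_0(Q)$ when $\varrho_0(Q)>0$. The set $\{\varrho_0\le s\}$ has measure at most $Cs^4$.

A matrix $T$ of full rank has a polar decomposition $T=QH$, with $Q\in V_N$ and $H>0$. Let $\lambda$ be the least eigenvalue of $H$, and put
$$\mathcal R(T):=\mathcal R_0(Q),\qquad\varrho(T):=\min\{1,\lambda\}\,\varrho_0(Q),$$
with $\varrho:=0$ on matrices of lower rank. Along a curve of full-rank matrices we have
$$(I-QQ^*)\dot Q=(I-QQ^*)\dot TH^{-1},\qquad(Q^*\dot Q)H+H(Q^*\dot Q)=Q^*\dot T-\dot T^*Q.$$
Hence $|\dot Q|\le C|\dot T|/\lambda$, which gives the Lipschitz bounds. The equivariance is clear.

Under $\gamma$, the factor $Q$ is uniformly distributed and independent of $H$. So the integral in \eqref{tube} is at most
$$C\delta^4\int(1+|T|)^4(1+\lambda^{-4})\,d\gamma.$$
Now $\lambda^{-2}\le\tr(T^*T)^{-1}=\sum_i\ell_i^{-2}$, where $\ell_i$ is the distance from the $i$-th column to the span of the others. Each $\ell_i$ is distributed as the length of a Gaussian vector in $\C^5$. Thus $\lambda^{-8}$ is integrable, and \eqref{tube} follows from the Cauchy--Schwarz inequality.
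\end{proof}

Let $A\in\A^p(\Omega)$, and let $S$ be given by Theorem \ref{thm.frame}, with rows $S_i$. Take independent standard Gaussian column vectors $\xi_i\in\C^N$ and define
$$T:=\sum_i\xi_iS_i.$$
Since $\sum_i\|S_i\|_{W^{1,2}}^2<\infty$, the series converges in mean square in $W^{1,2}(\Omega)$, and $DT=\sum_i\xi_iDS_i$. From now on $\varrho$ stands for the function $\varrho(T)$ on $\Omega$.

\begin{lemma}\label{lem.rand}
For almost every $x\in\Omega$ and all $\delta>0$,
\begin{align}
\E\big[\one_{\{\varrho\le\delta\}}|DT|^q\big]&\le C\delta^4|DS|^q&&\text{for }0\le q\le4,\label{mom1}\\
\E\big[\one_{\{\varrho\le\delta\}}(|DT|/\varrho)^q\big]&\le C(q)\delta^{4-q}|DS|^q&&\text{for }0\le q<4.\label{mom2}
\end{align}
Almost surely, $g:=\mathcal R(T)$ belongs to $W^{1,2}(\Omega,G)$ and $|A^g|\le C|DT|/\varrho$.
\end{lemma}

\begin{proof}
Since $S^*S=I$, the matrix $T(x)$ has law $\gamma$. Write $DS=S(S^*DS)+S^\perp$, so that $S^*S^\perp=0$. Then
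$$DT=T(S^*DS)+\sum_i\xi_iS_i^\perp.$$
The last sum is Gaussian, is independent of $T(x)$, and has $q$-th moment at most $C|DS|^q$. Hence \eqref{mom1} follows from \eqref{tube}. Summing over dyadic ranges of $\varrho$ gives \eqref{mom2}.

In particular, almost surely $\varrho>0$ almost everywhere and $|DT|/\varrho\in L^2$. Fix a Lipschitz function $\zeta:[0,\infty)\to[0,1]$ with $\zeta=0$ on $[0,1]$ and $\zeta=1$ on $[2,\infty)$. By \eqref{chain}, the bounded maps $\zeta(\varrho/\delta)\mathcal R(T)$ have covariant derivatives bounded by $C|DT|/\varrho$, uniformly in $\delta$. They converge to $g$ almost everywhere as $\delta\to0$. So $g\in W^{1,2}$ and $|A^g|=|Dg|\le C|DT|/\varrho$.
\end{proof}

\subsection{Proof of Corollary \ref{cor.gauge}}
We may replace $G$ by the universal cover of its identity component. This group is compact, and its gauge transformations project to $G$.

Let $1<p<2$. By \eqref{mom2} with $\delta=1$ and $q=2p$, Theorem \ref{thm.frame} and the maximal inequality, some outcome satisfies
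$$\int_\Omega|A^g|^{2p}\le C\int_\Omega|DS|^{2p}\le C\big(\|F_A\|_{L^p}^p+\tau^{2p}\big).$$
If $F_A\ne0$, choose $\tau^2=\|F_A\|_{L^p}$. If $F_A=0$, let $\tau\to0$. The corresponding gauges satisfy $dg=gA-A^gg$, so they are bounded in $W^{1,2}$, and a weak limit satisfies $A^g=0$. This proves (i).

For (ii), apply (i) with $p=3/2$. In the new gauges, $A_j$ is bounded in $L^3$, and we may assume $A_j\rightharpoonup A$. The forms $dA_j=F_{A_j}-A_j\wedge A_j$ are bounded both in $L^{3/2}$ and in $W^{-1,3}$. By interpolation, they are precompact in $W^{-1,2}_{loc}$. The div--curl lemma \cite{Murat}, applied to matrix entries, gives $A_j\wedge A_j\rightharpoonup A\wedge A$. Hence $F_{A_j}\to F_A$ as distributions, and therefore weakly in $L^2$. \qed

\subsection{Proof of Theorem \ref{thm.main}}
The statement involves only the Lie algebra $\g$, which is the direct sum of its center and a semisimple ideal. The curvature splits accordingly. On the center it is linear in $A$, and convolution gives the result. We may thus assume that $G$ is connected and simply connected.

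Let $1<p\le2$, $A\in\A^p(\Omega)$ and $F:=F_A$. If $F=0$, then $A=g^{-1}dg$ by Corollary \ref{cor.gauge}, and it suffices to approximate $g$ by smooth maps. Otherwise take $\tau^2=\|F\|_{L^p}$ in Theorem \ref{thm.frame}, so that
\begin{equation}\label{Sbound}
\int_\Omega|DS|^{2p}\le C\int_\Omega|F|^p.
\end{equation}

\emph{Cutting off near the singular set.} Let $g$ and $\zeta$ be as in Lemma \ref{lem.rand} and its proof. For $\delta\in(0,\frac12)$, set
$$a:=A^g,\qquad\chi:=\zeta(\varrho/\delta),\qquad b:=\chi a,\qquad A_\delta:=g^{-1}bg+g^{-1}dg.$$
Thus $A_\delta$ equals $A$ where $\varrho\ge2\delta$, and equals the flat connection $g^{-1}dg$ where $\varrho\le\delta$. On the set $\{\varrho\ge\delta\}$, Lemma \ref{lem.rand} and \eqref{chain} give
$$|a|+|d\chi|\le C\delta^{-1}|DT|.$$
In particular, $b\in L^{2p}$ almost surely. By \eqref{rules},
$$F_b-F_a=(\chi-1)F_a+d\chi\wedge a+(\chi^2-\chi)a\wedge a.$$
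It follows that
$$|A_\delta-A|\le C\one_{\{\varrho\le2\delta\}}\frac{|DT|}\varrho,\qquad
|F_{A_\delta}-F|\le\one_{\{\varrho\le2\delta\}}\Big(|F|+C\frac{|DT|^2}{\delta^2}\Big).$$
We take expectations, using \eqref{mom1}, \eqref{mom2} and \eqref{Sbound}. By Markov's inequality, for each $\delta$ there is an outcome satisfying both
\begin{equation}\label{cut}
\int_\Omega|A_\delta-A|^2\le C\delta^2\int_\Omega|DS|^2\quad\text{and}\quad
\int_\Omega|F_{A_\delta}-F|^p\le C\delta^{4-2p}\int_\Omega|F|^p.
\end{equation}

\emph{Smoothing.} Fix $\delta$ and such an outcome. We have $b\in L^{2p}$ and $db=F_b-b\wedge b\in L^p$. So there are $b_k$, smooth on $\bar\Omega$, with $b_k\to b$ in $L^{2p}$ and $db_k\to db$ in $L^p$. Hence $F_{b_k}\to F_b$ in $L^p$.

Choose $g_l\in C^\infty(\bar\Omega,G)$ converging to $g$ in $W^{1,2}$ and almost everywhere. The connections
$$g_l^{-1}b_kg_l+g_l^{-1}dg_l$$
are smooth, with curvature $g_l^{-1}F_{b_k}g_l$. Letting first $l\to\infty$ and then $k\to\infty$, they converge to $A_\delta$ in $L^2$, and their curvatures converge to $F_{A_\delta}$ in $L^p$.

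Finally, let $\delta\to0$ and take a diagonal sequence $A_j$. By \eqref{cut}, $A_j\to A$ in $L^2$. If $p<2$, then also $F_{A_j}\to F$ in $L^p$, which proves (ii). If $p=2$, then $\|F_{A_j}\|_{L^2}\le C\|F\|_{L^2}$. Since $A_j\to A$ in $L^2$, the curvatures converge to $F$ as distributions, and hence weakly in $L^2$. This proves (i). \qed

\section{Small curvature and partial regularity}

In this section $n\ge5$ and $G$ is any compact Lie group. For a ball $B$, we use the Morrey norms
$$[f]_{q,B}:=\sup_{x\in B,\,r>0}\Big(r^{4-n}\int_{B\cap B_r(x)}|f|^q\Big)^{1/q}.$$
The quantities $[F_A]_2$, $[\nabla A]_2$ and $[A]_4$ are scale invariant. We rely on three known results.
\begin{itemize}
\item The maximal operator satisfies $[Mf]_{2,B}\le C[f]_{2,B}$ \cite{CF}.
\item The Newtonian potential $v$ of a function $f$ supported in $B$ satisfies $[\nabla v]_{2,B}+[v]_{4,B}\le C[f]_{4/3,B}$ \cite{Adams}.
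\item There is $\varepsilon_1>0$ such that every connection $a$ which is smooth on $\bar B$, with $[F_a]_{2,B}\le\varepsilon_1$, is gauge equivalent to a connection $b$ with $d^*b=0$ and $[\nabla b]_{2,B}+[b]_{4,B}\le C[F_a]_{2,B}$ \cite{MR,TT}.
\end{itemize}

\subsection{Coulomb gauges for $L^2$ connections}
When the curvature is small in the Morrey norm, the construction of Theorem \ref{thm.frame} never needs new rows, and it produces a gauge transformation.

\begin{proposition}\label{prop.coul}
There is $\varepsilon_0>0$ with the following property. If $A\in\A^2(B_1)$ and $[F_A]_{2,B_1}\le\varepsilon$, with $0<\varepsilon\le\varepsilon_0$, then there is $g\in W^{1,2}(B_{1/2},G)$ such that $b:=A^g$ satisfies
\begin{equation}\label{coul}
d^*b=0,\qquad[\nabla b]_{2,B_{1/2}}+[b]_{4,B_{1/2}}\le C\varepsilon.
\end{equation}
\end{proposition}

\begin{proof}
Take $\Omega=B_1$ and $F=F_A$. Since $[MF]_{2,B_1}\le C\varepsilon$, there is a constant $C_1$ such that every set $\Omega\cap B_\rho(x)$, with $x\in\Omega$ and $\rho\le2$, contains a point of $Z$ where
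$$MF\le C_1\varepsilon\rho^{-2}.$$
Let $\tau^2:=C_1\varepsilon$ and $t_k:=K^k\tau$. Taking $\rho=2$, we find a point $x_0\in Z_\tau$. Choose $\varepsilon_0$ so small that $\kappa/\tau\ge2$ and $C_1\varepsilon K^2\le\kappa^2$.

We claim that every point of $\Omega$ is at distance less than $\rho:=\kappa/t_{k+1}$ from $Z_{t_k}$. If $\rho\ge2$, use the point $x_0$. Otherwise the claim follows from $C_1\varepsilon\rho^{-2}\le t_k^2$.

We can therefore run the induction of Section \ref{sec.ind} with part (ii) of Lemma \ref{lem.ext}, starting from $E=\{x_0\}$ and $S(x_0)=I$. It yields $S\in W^{1,2}(B_1,G)$ such that $a:=A^S$ satisfies
$$|a|^2=|DS|^2\le C(MF+\varepsilon).$$
Thus $[a]_{4,B_1}^2\le C\varepsilon$, and $da=F_a-a\wedge a$ satisfies $[da]_{2,B_1}\le C\varepsilon$.

Convolution preserves these bounds. Hence there are $a_k$, smooth on $\bar B_{1/2}$, with $a_k\to a$ in $L^4(B_{1/2})$ and $[F_{a_k}]_{2,B_{1/2}}\le C\varepsilon$. For $\varepsilon_0$ small, the theorem of \cite{MR,TT} provides gauge transformations $h_k$ such that $b_k:=a_k^{h_k}$ satisfies \eqref{coul}.

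Since $dh_k=h_ka_k-b_kh_k$, the maps $h_k$ are bounded in $W^{1,4}$. Along a subsequence, $h_k\to h$ weakly in $W^{1,4}$ and almost everywhere, while $b_k\to b$ weakly in $W^{1,2}$. In the limit $b=a^h$, and \eqref{coul} persists. We take $g:=hS$.
\end{proof}

\subsection{Proof of Theorem \ref{thm.reg}}
Let $\Sigma$ be the set of points with no neighborhood in which $A$ is gauge equivalent to a smooth connection. It is relatively closed. Since $|F_A|^2\in L^1_{loc}$, we have
$$r^{4-n}\int_{B_r(x)}|F_A|^2\to0\qquad\text{as }r\to0$$
for $\mathcal H^{n-4}$-almost every $x$. It suffices to show that such points are not in $\Sigma$.

The second identity in \eqref{ym} implies that $r^{4-n}\int_{B_r(y)}|F_A|^2$ is nondecreasing in $r$, for every center $y$; this is Price's monotonicity formula \cite{Price}. So, after translating and rescaling, we may assume that $x=0$ and $[F_A]_{2,B_1}\le\varepsilon$, with $\varepsilon$ as small as we wish. Let $b=A^g$ be given by Proposition \ref{prop.coul}.

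By approximation, the first identity in \eqref{ym} holds for all compactly supported $\varphi\in W^{1,2}\cap L^\infty$. This class is preserved by conjugation by $g$, so $b$ is also a weak Yang--Mills connection. As $d^*b=0$, we obtain
$$\Delta b=f,\qquad|f|\le C(|b||\nabla b|+|b|^3)\qquad\text{in }B_{1/2}.$$

We conclude with the usual decay argument (compare \cite{MR,TT}). For $y\in B_{1/4}$ and $\rho\le1/4$, set
$$\mathcal N(\rho):=[\nabla b]_{2,B_\rho(y)}+[b]_{4,B_\rho(y)}\le C\varepsilon.$$
H\"older's inequality gives $[f]_{4/3,B_\rho(y)}\le C\mathcal N(\rho)^2$. Let $v$ be the Newtonian potential of $f\one_{B_\rho(y)}$. Then
$$[\nabla v]_{2,B_\rho(y)}+[v]_{4,B_\rho(y)}\le C\varepsilon\mathcal N(\rho).$$
The difference $b-v$ is harmonic in $B_\rho(y)$, so
$$|b-v|+\rho|\nabla(b-v)|\le C\rho^{-1}\mathcal N(\rho)\qquad\text{on }B_{\rho/2}(y).$$
Hence $\mathcal N(\theta\rho)\le C(\theta+\varepsilon)\mathcal N(\rho)$ for $\theta\le\frac12$.

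Choose first $\theta$ and then $\varepsilon$ so that $C(\theta+\varepsilon)\le\theta^{3/4}$. Iterating gives $\mathcal N(\rho)\le C\rho^{3/4}$, and therefore
$$\int_{B_\rho(y)}|f|\le C\rho^{n-3}\mathcal N(\rho)^2\le C\rho^{n-3/2}.$$
The Newtonian potential of $f\one_{B_{1/4}}$ is thus bounded, and $b$ is locally bounded in $B_{1/4}$. Then $|\Delta b|\le C(1+|\nabla b|)$ near the origin. Elliptic bootstrapping shows that $b$ is smooth there, so $0\notin\Sigma$. \qed

\end{document}
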